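# Boundedness of special Cremona transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cremona transformations resolved by one blow-up along a smooth connected centre form finitely many families, over all dimensions together. Their degree is at most 5. We classify those of degree at least 4, and those of degree 3 up to one numerical type. We also classify the varieties that are smooth blow-ups of projective space in two ways, and answer a question of Russo. Hartshorne's conjecture is not assumed.

## 1. Introduction

We work over $\mathbb C$. A Cremona transformation $\varphi:\mathbb P^n\dashrightarrow\mathbb P^n$ has *type* $(d,b)$ if it has degree $d\ge2$ and its inverse has degree $b$. It is *special* if its base scheme is smooth and connected. Classifying special Cremona transformations is a classical open problem; see [FH].

### Previous results

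- Ein and Shepherd-Barron [ES] classified the transformations of type $(2,2)$ and those with base locus of codimension 2.
- Crauder and Katz [CK1] treated base loci of dimension at most 2. Staglianò [S1, S2] treated dimension 3, which completes the cases $n\le6$. For $n=7$ he found one candidate, whose existence was left open.
- Russo [R] studied the types $(2,b)$. He asked whether there is an example with $b\ge4$ whose base locus has positive even secant defect.
- Crauder and Katz [CK2] considered all transformations resolved by one blow-up along a smooth connected centre. *Assuming Hartshorne's conjecture* on complete intersections, they showed that these are special.
- When both $\varphi$ and $\varphi^{-1}$ are resolved in this way, Sarkar [Sa] settled the case of centres of different dimensions. The equal-dimensional case remained open. Even under Hartshorne's conjecture, four cases, with $n=7,9,11,15$, were undecided [Sa, Theorem B].

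To my knowledge, no unconditional bound on $d$ was known, and no bound on $n$ was known even conditionally.

### New results

**Theorem.** *Let $\varphi$ be a Cremona transformation of $\mathbb P^n$ of type $(d,b)$. Suppose it becomes a morphism after blowing up a smooth connected subvariety $X$ of dimension $r$.*

**(A)** *$\varphi$ is special, with base scheme $X$.*

**(B)** *If $d\ge3$, one of the following holds.*

1. *$n=d=b\in\{3,4,5\}$, and $X$ is defined by the maximal minors of an $n\times(n+1)$ matrix of linear forms.*
2. *$n=4$, $(d,b)=(3,2)$, and $X$ is a quintic elliptic scroll.*
3. *$n=6$, $(d,b)=(3,5)$, and $X$ is a Pfaffian threefold of degree 14 or a conic bundle of degree 13 over $\mathbb P^2$.*
4. *$n=8$, $(d,b)=(4,7)$, and $X$ is defined by the $8\times8$ Pfaffians of a $9\times9$ skew matrix of linear forms.*
5. *$n=9$, $(d,b)=(3,7)$ and $r=5$.*

*Cases 1–4 occur.*

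**(C)** *If $d=2$, then either $b=2$ and $X$ is one of the four Severi varieties, or $n=2r+2$, $b=r+2$ and $r\le99$.*

Part (C) answers Russo's question negatively, since the secant defect is $2r+2-n$.

**Corollary 1.** *These transformations form finitely many families. They satisfy $d\le5$, $n\le200$, and Hartshorne's bound $r\le 2n/3$.*

Indeed, for fixed $n$ and $d$, the linear systems defining special Cremona transformations form a constructible subset of a Grassmannian.

**Corollary 2.** *Suppose a variety has two different contractions onto $\mathbb P^n$, each a blow-up along a smooth connected centre. Then the resulting Cremona transformation is determinantal with $n\in\{3,4,5\}$, or is the quadro-cubic transformation of $\mathbb P^4$ or its inverse, or is given by the quadrics through a Severi variety.*

Indeed, both $(n,d,b)$ and $(n,b,d)$ must appear in the Theorem.

I do not decide whether case (B5) occurs, or whether $4\le r\le99$ occurs in the second alternative of (C). The constant 200 is not optimized.

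### Method

The starting point of [S1], which goes back to [CK1, ES], is that the resolution of $\varphi$ is generically a blow-up in two ways. Comparing the two expressions for its canonical class constrains the base locus. We make the same comparison for the Pontryagin class $p_1=c_1^2-2c_2$. This handles the base loci whose canonical class is an integer multiple of the hyperplane class. One infinite series of numerical types remains. There we show that $X$ is fibred, and that the fibres have Segre numbers that are too large.

## 2. Set-up and quoted results

Let $\pi:B\to\mathbb P^n$ be the blow-up of $X$, with exceptional divisor $E$, and let $\psi=\varphi\circ\pi$. Put
$$H=\pi^*\mathcal O(1),\qquad L=\psi^*\mathcal O(1),\qquad N=N_{X/\mathbb P^n},\qquad \lambda=\deg X.$$
We also write $H$ for the hyperplane class of $X$, and $\equiv$ for numerical equivalence.

Since $B$ has Picard number 2, the exceptional locus of $\psi$ is a prime divisor $E'$. Let $Z=\psi(E')$, with its reduced structure. Away from $\operatorname{Sing}Z$, the map $\psi$ is the blow-up of $Z$ [ES, Theorem 1.1]. Write
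$$\operatorname{codim}X=e+1,\qquad \operatorname{codim}Z=e'+1.$$

Both $(H,E)$ and $(L,E')$ are bases of $\operatorname{Pic}B$. If $a$ denotes the index of $\langle H,L\rangle$, then
$$L=dH-aE,\qquad H=bL-aE'.$$
The base scheme of $\varphi$ equals $X$ exactly when $a=1$. Comparing $K_B=-(n+1)H+eE$ with $K_B=-(n+1)L+e'E'$ gives
$$a(n+1)=de+e'=be'+e.\tag{1}$$
The variety $X$ is not linear, since otherwise the second contraction of $B$ would not be birational. Intersecting $L$ with a general secant line therefore gives $d\ge2a$.

Segre classes are normalized by $s(\mathcal G)=c(\mathcal G^*)^{-1}$. We use the following results.

**(F1)** (Barth–Larsen; see [L].) Restriction $H^i(\mathbb P^n,\mathbb Z)\to H^i(X,\mathbb Z)$ is bijective for $i\le2r-n$. In particular, $\operatorname{Pic}X=\mathbb ZH$ if $2r-n\ge2$.

**(F2)** (Khovanskii–Teissier, Fulton–Lazarsfeld; see [L].) The mixed intersection numbers of two nef divisors form a log-concave sequence without internal zeros. Schur classes of a nef, possibly $\mathbb Q$-twisted, bundle are nonnegative on effective cycles.

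**(F3)** ([F, §12.2].) If a variety $V$ of codimension $k$ is a component of the intersection of $k$ members of a very ample system $|D|$, then $D^k-[V]$ is represented by an effective cycle.

**(F4)** ([ES].) A special transformation with $e=1$ is as in (B1) or (B2). One of type $(2,2)$ has a Severi variety as base locus.

**(F5)** (See [S2, §1].) If $\varphi$ is special, then $h^0(\mathcal I_X(d-1))=0$ and $h^0(\mathcal I_X(d))=n+1$. Moreover $H^i(\mathcal I_X(t))=0$ for $i>0$ and $t\ge d-e'$.

**(F6)** (Fulton–Hansen, Zak; see [Z].) Let $V$ be a smooth projective variety of dimension $v$. If $\dim\operatorname{Tan}V<2v$, then $\operatorname{Tan}V=\operatorname{Sec}V$. If $\dim\operatorname{Sec}V<3v/2+1$, then $\operatorname{Sec}V$ is the linear span $\langle V\rangle$. If $V\subset\mathbb P^n$ and $3v>2(n-1)$, then $V$ is linearly normal.

## 3. Comparing Pontryagin classes

Let $j:E\to B$ be the inclusion. Apply Grothendieck–Riemann–Roch to
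$$0\to T_B\to\pi^*T_{\mathbb P^n}\to j_*\big(\pi^*N/\mathcal O_E(E)\big)\to0.$$
Since $p_1=2\operatorname{ch}_2$, this gives the standard formula (cf. [F, §15.4])
$$p_1(B)=(n+1)H^2+(e+2)E^2-2j_*\pi^*c_1(N).\tag{2}$$
For a centre of codimension 2, the key formula [F, §6.7] also gives
$$j_*\pi^*c_1(N)=E^2+\lambda H^2.\tag{3}$$

**Proposition 3.** *Suppose $2K_X$ is numerically an integer multiple of $H$. Define $\theta\in\mathbb Z$ by*
$$2a\,c_1(N)\equiv\big(ae+(e+2)d-\theta\big)H.$$

*(i) If $e'\ge2$, then $b=d$, $e=e'$ and $\theta d=2-(a-1)e$. In particular, if $a=1$ then $d=b=2$.*

*(ii) If $e'=1$ and $e\ge2$, then $a=1$, $e=2$, $n=2d$, $b=2d-1$ and $K_X\equiv0$. Moreover $H^2L^{n-2}=2d^2-3d+2$.*

*Proof.* Substituting $aE=dH-L$ in (2) and using (1), we get
$$a^2p_1(B)\equiv(ae'+\theta d)H^2+\big(ae-(e+2)d-\theta\big)HL+(e+2)L^2.\tag{4}$$

(i) A general fibre of $E'\to Z$ is a $\mathbb P^{e'}$ whose normal bundle is the sum of $\mathcal O(-1)$ and a trivial bundle. On a plane in this fibre, $p_1(B)$ has degree $e'+2$, $L$ is trivial, and $H=\mathcal O(a)$. Hence
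$$ae'+\theta d=e'+2.\tag{5}$$

A general plane in the target misses $Z$. On its preimage, $p_1(B)$ has degree $n+1$, $L=\mathcal O(1)$ and $H=\mathcal O(b)$. By (4) and (5),
$$(e'+2)b^2+\big(ae-(e+2)d-\theta\big)b+e+2=a^2(n+1).$$
By (1), there is a rational $t>0$ with $e=t(b-1)$, $e'=t(d-1)$ and $a(n+1)=t(db-1)$. Multiply the last display by $d$ and eliminate $\theta$ using (5). The result is
$$(b-d)(db-1)\big(2+(a-1)t\big)=0.$$
So $b=d$ and $e=e'$, and (5) gives the remaining assertions.

(ii) Here $b=e(d-1)+1$. The fibres of $\psi$ of dimension at least 2 fill a proper closed subset of $E'$. Their image has codimension at least 4, so a general $\mathbb P^3$ in the target avoids it. Since $-K_B$ is $\psi$-ample, near each one-dimensional fibre $\psi$ is the blow-up of a smooth centre of codimension 2 [AW, (4.1)]. Thus $T=\psi^{-1}(\mathbb P^3)$ is the blow-up of $\mathbb P^3$ along a smooth curve of degree $z=\deg Z$.

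On $T$ we have
$$L^3=1,\qquad HL^2=b,\qquad u:=H^2L=b^2-a^2z>0,\qquad v:=H^3.$$
Also $du-b=aEHL\ge0$, and $u^2\ge bv$ by (F2).

Apply (2) and (3) to $T\to\mathbb P^3$. As $N_{T/B}=L^{\oplus(n-3)}$, we obtain
$$p_1(B)|_T=(n+1-2z)L^2+E'^2.$$
Comparison with (4) gives
$$wH^2+(m-\theta)HL-\nu L^2\equiv0\quad\text{on }T,\tag{6}$$
where
$$\begin{aligned}
w&=\theta d+a-1,\\
m&=(e-2)(d-1)+(a-1)e=b+1-2d+(a-1)e\ \ge0,\\
\nu&=2u-b(b-a)+(a-1)e-2.
\end{aligned}$$
Intersecting (6) with $L$ and with $H$ gives $wu+(m-\theta)b=\nu$ and $wv+(m-\theta)u=\nu b$. Therefore
$$\nu=\theta(du-b)+(a-1)u+mb,\tag{7}$$
$$w(u^2-bv)=-a^2z\,\nu.\tag{8}$$
In particular, $w\nu\le0$.

Suppose $\theta<0$. Then $w<0$, so $\nu\ge0$. The definition of $\nu$ and equation (7) give
$$2u>b(b-a)-(a-1)e,\qquad (d-a+1)u\le(m+1)b.$$
If $a=1$, these imply $b(b-1)<2u\le(b+2-2d)b$, which is false. If $a\ge2$, then $d\ge2a$ gives $d-a+1\ge3$ and $(a-1)e<b/2$. Hence
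$$\tfrac32b\left(b-a-\tfrac12\right)<3u<b\left(\tfrac32b+2-2d\right).$$
This forces $2d<\frac32a+\frac{11}4$, contrary to $d\ge2a\ge4$.

So $\theta\ge0$, and every term on the right of (7) is nonnegative. If $a\ge2$, then $w>0$ and $\nu>0$, which is impossible. Thus $a=1$.

If $\theta>0$, then $w>0$ and so $\nu=0$. Then $du\ge2u=b(b-1)+2>b$, and (7) gives $\nu>0$, a contradiction.

Hence $\theta=w=0$. Now (8) gives $\nu=0$, and (7) gives $m=0$, that is, $e=2$. The other assertions follow from (1), $\theta=0$ and $\nu=0$. ∎

## 4. Proof of (A)

Suppose $a\ge2$. Crauder and Katz proved that $r\le2n/3$ implies $a=1$ ([CK2, Theorem 1]; see also [Sa, Lemma 2.7]). So $r>2n/3$. Then $\operatorname{Pic}X=\mathbb ZH$ by (F1), and Proposition 3(ii) leaves two cases.

**Case $e'\ge2$.** By Proposition 3(i), $b=d$, $e=e'\ge2$, and $d$ divides $(a-1)e-2\ge0$.

We have $E^iH^{n-i}=0$ for $0<i\le e$. So, modulo $a^{e+1}$, the numbers $1=L^n$ and $b=HL^{n-1}$ are congruent to $d^n$ and $d^{n-1}$. Thus $a^{e+1}$ divides $db-1=d^2-1$, and
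$$d^2>a^{e+1}\ge(a-1)^2e^2.$$
Hence $(a-1)e=2$. It follows that $a=e=2$, $\theta=0$, $n=d$ and $c_1(N)=(d+1)H$.

Since $n-3>2n/3$, we have $n\ge10$. By (F1) and the self-intersection formula $c_3(N)=\lambda H^3$, each $c_i(N)$ is an integer multiple of $H^i$. Expanding $E(dH-2E)^{n-1}$ then shows that $4\lambda$ divides
$$EL^{n-1}=(d^2-1)/2.$$

On the other hand, the twisted bundle $N^*\langle\frac d2H\rangle$ is nef. Write its Chern classes as $\gamma_iH^i$. Then $\gamma_1=d/2-1$, and (F2) gives $\gamma_2\ge0$ and $\gamma_3\le\gamma_1\gamma_2$. So
$$\lambda=(d/2)^3-\gamma_1(d/2)^2+\gamma_2(d/2)-\gamma_3\ge d^2/4,$$
a contradiction.

**Case $e=e'=1$.** Here $b=d$, $a(n+1)=d+1$ and $n\ge7$. By (3), there are integers $\gamma_1,\gamma_2$ with $L^2=\gamma_1HL-\gamma_2H^2$. So the positive integers $m_i=H^{n-i}L^i$ satisfy
$$m_{i+2}=\gamma_1m_{i+1}-\gamma_2m_i.$$
Put $\Delta_i=m_{i+1}^2-m_im_{i+2}\ge0$. Then $\Delta_{i+1}=\gamma_2\Delta_i$, while
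$$\Delta_0=a^2\lambda,\qquad 0<\Delta_{n-2}=a^2\deg Z<d^2<a^2(n+1)^2.$$
Thus $\gamma_2>0$ and $\gamma_2^{n-2}<(n+1)^2/2\le2^{n-2}$, so $\gamma_2=1$.

Recall that $m_0=1$ and $m_1=d$. If $\gamma_1\ge2$, the sequence increases strictly, contrary to $m_n=1$. If $\gamma_1\le1$, then $m_3<0$. Both are impossible. ∎

From now on $a=1$. Put $\mathcal E=N^*(d)$. This bundle is globally generated, and
$$s_i(\mathcal E)H^{r-i}=E\,L^{e+i}H^{r-i}.\tag{9}$$

## 5. Proof of (B)

Let $d\ge3$. By (F4), we may assume $e\ge2$. By (1),
$$2r-n=(d-2)e+e'-3.$$

If this is at most 1, then $d=3$ and $(e,e')$ is $(2,1)$, $(3,1)$ or $(2,2)$. The first pair gives (B3), by [S2, Theorem 0.5]. The second gives (B5). The third has $n=7$ and is excluded in §5.1.

Otherwise $\operatorname{Pic}X=\mathbb ZH$. Proposition 3 then shows that $X\subset\mathbb P^{2d}$ has codimension 3 and trivial canonical bundle, and $2r-n=2d-6\ge2$ gives $d\ge4$. We treat this in §§5.2–5.3.

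### 5.1. There is no example in $\mathbb P^7$

By [S2, Theorem 0.6], $X$ would be a fourfold of degree 12, fibred over $\mathbb P^1$ with general fibre $F$ a sextic del Pezzo threefold. Such an $F$ is $(\mathbb P^1)^3$ or $\mathbb P(T_{\mathbb P^2})$. It has
$$c_1=2H,\qquad H^3=6,\qquad c_2H=12,\qquad c_3\in\{8,6\}.$$
From $c(N_{F/\mathbb P^7})=(1+H)^8/c(T_F)$ we get
$$c_3(N_{F/\mathbb P^7})=96-c_3(F)\in\{88,90\}.$$
But $N_{F/X}$ is trivial and $c_3(N)=12H^3$. So the same number equals $12\cdot6=72$, a contradiction.

### 5.2. There is no example with $d\ge5$

By (F1) and $c_3(N)=\lambda H^3$, we have $c_i(\mathcal E)=\gamma_iH^i$ with integers $\gamma_i\ge0$. Since $K_X=0$,
$$\gamma_1=d-1,\qquad \lambda=d^2+d\gamma_2-\gamma_3.$$
Write $s_i(\mathcal E)=\sigma_iH^i$. Then $\sigma_0=1$ and
$$\sigma_i=\gamma_1\sigma_{i-1}-\gamma_2\sigma_{i-2}+\gamma_3\sigma_{i-3},$$
where terms of negative index are zero. By (9) and Proposition 3(ii),
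$$\lambda\sigma_r=db-1=(2d+1)(d-1),$$
$$\lambda\sigma_{r-1}=d(2d^2-3d+2)-b=(2d+1)(d-1)^2.$$
By (F2), $\sigma_0,\dots,\sigma_r$ is a log-concave sequence of positive integers. We draw three consequences.

- Since $\sigma_{r-1}=(d-1)\sigma_r\ge\sigma_1$, we have $\sigma_2\ge d-1$. Equivalently, $\gamma_2\le(d-1)(d-2)$.
- The inequality $\sigma_2^2\ge\sigma_1\sigma_3$ says that $\gamma_3\le\gamma_2^2/(d-1)$.
- Since $\sigma_r\ge1$, we have $d\gamma_2-\gamma_3\le d^2-d-1$.

So the concave function $g(x)=dx-x^2/(d-1)$ satisfies $g(\gamma_2)\le d^2-d-1$. For $d\ge5$ it exceeds this value at $x=d+1$ and at $x=(d-1)(d-2)$. Hence $\gamma_2\le d$.

If $\gamma_2\le2d-6$, the recurrence gives $\sigma_i\ge2\sigma_{i-1}$ by induction. This contradicts $\sigma_r<\sigma_{r-1}$.

The only other possibility is $d=\gamma_2=5$, and then the inequalities force $\gamma_3=6$. The sequence begins $1,4,11,30,89$. It is not log-concave, since $30^2<11\cdot89$.

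### 5.3. The case $d=4$

Here $X\subset\mathbb P^8$ is a fivefold with $K_X=0$. Kodaira vanishing, (F1) and Serre duality give $H^i(\mathcal O_X(t))=0$ for $0<i<5$ and all $t$. By (F5) and (F6), $H^1(\mathcal I_X(t))=0$ for $t\ne2$.

The Hilbert polynomial $P$ of $X$ is odd of degree 5, with $P(1)=9$, $P(3)=165$ and $P(4)=486$. Its sixth difference vanishes, so
$$P(4)-6P(3)+14P(2)-14P(1)=0.$$
Thus $P(2)=45=h^0(\mathcal O_{\mathbb P^8}(2))$. As $X$ lies on no quadric, $H^1(\mathcal I_X(2))=0$ as well.

So $X$ is arithmetically Gorenstein of codimension 3. By [BE], its ideal is generated by the submaximal Pfaffians of a skew matrix. The minimal resolution is self-dual, with generators in degrees $d_i\ge4$ and first syzygies in degrees $9-d_i$. Syzygies have degree at least 5, so every $d_i$ equals 4. There are nine generators by (F5), and the matrix is linear. This is (B4).

Cases (B1)–(B3) are known to occur [ES, S2]. For (B4) we recall the standard construction. Let $A(x)$ be a general $9\times9$ skew matrix of linear forms on $\mathbb P^8$. Its Pfaffian locus $X$ is a smooth connected fivefold, because rank at most 4 occurs in codimension 10. The Pfaffians define the map $x\mapsto\ker A(x)$.

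For fixed $y$, the equation $A(x)y=0$ imposes at most eight independent linear conditions on $x$, since $y^{T}A(x)y=0$. The kernels over points of $X$ sweep out a set of dimension at most 7. So a general fibre of the map is a nonempty linear space, and the map is birational. ∎

## 6. Proof of (C)

Let $d=2$. Then $\operatorname{Sec}X=\pi(E')$ is a hypersurface, and the general entry locus of $X$ is a smooth quadric of dimension $2r+2-n=e'-1$ ([ES], [R], [S1, §1]). By (F5), $X$ is nondegenerate and linearly normal.

### 6.1. The case $e'\ge2$

Two general points of $X$ lie on an irreducible conic in $X$. By [IR1, Theorem 2.2], either $\operatorname{Pic}X=\mathbb ZH$, or $X$ is one of the following:

- the Veronese variety $v_2(\mathbb P^r)$;
- its projection from the span of $v_2(\mathbb P^s)$, for a linear $\mathbb P^s\subset\mathbb P^r$;
- a Segre product of two projective spaces;
- a hyperplane section of such a product, both factors having dimension at least 2.

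A dimension count shows that, in this list, the secant variety is a hypersurface only for $v_2(\mathbb P^2)$, for $\mathbb P^2\times\mathbb P^2$ and for the hyperplane section of the latter. So in every case $2K_X$ is an integer multiple of $H$. Proposition 3(i) gives $b=2$, and $X$ is a Severi variety by (F4).

### 6.2. The case $e'=1$

By (1), $n=2r+2$, $e=r+1$ and $b=r+2$. Suppose that $r\ge100$. By Proposition 3(ii),
$$K_X\text{ is not numerically an integer multiple of }H.\tag{10}$$

We study lines on $X$ through the second fundamental form, as in [R, IR2]. Fix a general point $x\in X$, and let $\Lambda\subset\mathbb P(T_xX)=\mathbb P^{r-1}$ be the scheme of lines in $X$ through $x$. It is smooth, though possibly empty or disconnected. As $X$ is cut out by quadrics, $\Lambda$ is the base scheme of the second fundamental form
$$\mathrm{II}:\mathbb P^{r-1}\dashrightarrow\mathbb P(N_x)=\mathbb P^{r+1}.$$
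The graph of $\mathrm{II}$ is $\Gamma=\operatorname{Bl}_\Lambda\mathbb P^{r-1}$. Let $G$ be its exceptional divisor, and let $h$ and $\xi=2h-G$ be the two hyperplane classes. Put
$$\alpha=\xi^{r-1},\qquad\beta=h\xi^{r-2}.$$

**Step 1: $\alpha+\beta\le b^3/6$.**

Let $Q\subset\mathbb P^{n-1}\times\mathbb P^{r+1}$ be the blow-up, along $\mathbb P(T_xX)$, of the space of lines through $x$. Denote its two hyperplane classes again by $h$ and $\xi$. Then $h^{2r+1-i}\xi^i$ equals 1 for $i\le r+1$ and 0 otherwise. Let $X'\subset Q$ be the closure of the image of $X$ under projection from $x$. It has dimension $r$.

The quadrics through $X$ that are singular at $x$ form a vector space of dimension $r+1$. They are cones with vertex $x$ containing the tangent space. So a basis gives $r+1$ members of $|h+\xi|$ on $Q$.

We claim that $X'$ is a component of their intersection. These quadrics correspond to the linear equations of $\psi(E_x)$, where $E_x=\pi^{-1}(x)$. Any common zero outside $X$ therefore lies in a positive-dimensional fibre of $\psi$ over $\psi(E_x)\cap Z$. That set has dimension at most $r$, because $E_x\not\subset E'$. Near a general secant line, the fibres of $\psi$ have dimension at most 1. So the $(r+1)$-dimensional cone over $X$ with vertex $x$ is a component of the common zero set. This proves the claim.

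The exceptional divisor of $Q$ has class $h-\xi$, and its intersection with $X'$ contains $\Gamma$. By (F3),
$$\begin{aligned}
\alpha+\beta&\le(h+\xi)(h-\xi)\xi^{r-2}\cdot X'\le h^2\xi^{r-2}\cdot X'\\
&\le h^2\xi^{r-2}(h+\xi)^{r+1}=\sum_{i=0}^3\binom{r+1}{i}\le\frac{b^3}6.
\end{aligned}$$

**Step 2: $\Lambda$ has a component of dimension $p$, whose span has codimension $y$ in $\mathbb P^{r-1}$, such that**
$$1\le y\le4,\qquad 2^{\,r-1-p}\le\tfrac23b^3,\qquad r-1-p<r/5.\tag{11}$$

First, no component of $\Lambda$ spans $\mathbb P^{r-1}$. If one did, consider the quotient of $X$ by chains of lines of the corresponding family [K, IV.4.16]. Its fibre through $x$ would have tangent space $T_xX$, so the quotient would be a point. The class of a line would then generate $N_1(X)$ [K, IV.3.13.3], contradicting (10).

Let $\Lambda_i$ be a component, of dimension $p_i$, whose span has codimension $y_i\ge1$. Let $G_i$ be its exceptional divisor. The bundle $N^*_{\Lambda_i}(2)$ is globally generated and has $\mathcal O(1)^{\oplus y_i}$ as a direct summand. Its Segre class is thus $(1-h)^{-y_i}$ times the Segre class of a globally generated bundle. Consequently the numbers
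$$G_ih^j\xi^{r-2-j}=s_{p_i-j}\big(N^*_{\Lambda_i}(2)\big)h^j$$
are nonincreasing in $j$ and vanish for $j>p_i$. Moreover
$$\binom{p_i+y_i-1}{y_i-1}\le G_i\xi^{r-2}\le G\xi^{r-2}=2\beta-\alpha\le b^3/3.\tag{12}$$

If $\Lambda$ were empty, then $\alpha=2^{r-1}$, contrary to Step 1. Take a component $\Lambda_1$ of maximal dimension $p$, and put $y=y_1$. Then
$$2^{r-1}=\alpha+\sum_{j=0}^{p}2^jGh^j\xi^{r-2-j}\le\alpha+(2^{p+1}-1)(2\beta-\alpha)\le2^{p+2}\beta.$$
So $2^{r-1-p}\le\frac23(r+2)^3$, which is less than $2^{r/5}$ for $r\ge100$.

Finally, $\binom{p+4}4>(4r/5)^4/24>b^3/3$. Hence (12) gives $y\le4$.

**Step 3: a fibration and its Segre numbers.**

Since $p\ge(r-1)/2$, results of Beltrametti–Sommese–Wiśniewski, Wiśniewski and Hwang apply, as collected in [IR3, Theorem 2.1]. They give a Mori contraction $q:X\to Y$ of this family of lines. Its fibre $F$ through $x$ satisfies $\operatorname{Pic}F=\mathbb ZH$ and $-K_F=(p+2)H$, and $\Lambda_1$ spans $\mathbb P(T_xF)$. Put
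$$f=\dim F=r-y,\qquad k=f-1-p<r/5.$$

By (F6), $\operatorname{Sec}\Lambda_1=\mathbb P(T_xF)$. So a point of $\Lambda\cap\mathbb P(T_xF)$ outside $\Lambda_1$ would lie on a secant or tangent line of $\Lambda_1$. That line would lie in $\Lambda$, because $\Lambda$ is cut out by quadrics. This is impossible, since $\Lambda_1$ is a connected component. Hence $\Lambda_1=\Lambda\cap\mathbb P(T_xF)$ is itself cut out scheme-theoretically by quadrics.

Ionescu and Russo [IR2] proved that a smooth variety cut out by quadrics, of dimension greater than twice its codimension, is a complete intersection. Thus $\Lambda_1$ is a complete intersection of $k$ quadrics in $\mathbb P(T_xF)$.

The quadrics of the second fundamental form of $F$ vanish on $\Lambda_1$, so they span a space of dimension at most $k$. Therefore $\dim\operatorname{Tan}F\le f+k$. By (F6), $\dim\langle F\rangle=f+k'$ for some $k'\le k$.

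Since $N_{F/X}$ is trivial, there is an exact sequence
$$0\to\mathcal E|_F\to N^*_{F/\langle F\rangle}(2)\oplus\mathcal O_F(1)^{\oplus(n-f-k')}\to\mathcal O_F(2)^{\oplus y}\to0.$$
The outer terms are nef, so $N^*_{F/\langle F\rangle}(2)$ is nef. By adjunction its first Chern class is $(k'-k)H$. Hence $k'=k$, and by (F2) its Segre classes $s_i$ have degree zero for all $i\ge1$.

Put $M=b-k$, so that $M>4b/5$ and $n-f-k=M+y$. For $0\le j\le f$, the exact sequence gives
$$s_j(\mathcal E|_F)H^{f-j}=A_j\deg F,\qquad\text{where}\quad\sum_jA_jt^j=\frac{(1-2t)^y}{(1-t)^{M+y}}.\tag{13}$$
In particular, $A_j\ge0$ for $0\le j\le f$.

**Step 4: $A_{f-1}\le2b^6$.**

We claim that $F$ is an irreducible component of $X\cap\langle F\rangle$. Otherwise $q$ would be nonconstant on a larger component. That component would meet another fibre of $q$ in dimension at least $f+1-y\ge k$. This subvariety of $\langle F\rangle=\mathbb P^{f+k}$ would be disjoint from $F$, which is impossible.

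So $F$ is a component of the intersection of $X$ with $y$ general hyperplanes containing $\langle F\rangle$. By (F3) and (9),
$$A_{f-1}\le s_{f-1}(\mathcal E)H^{y+1}=EL^{n-y-2}H^{y+1}\le2L^{n-y-2}H^{y+2}\le2b^{y+2}\le2b^6.$$
Here we used that $E=2H-L$, that $H$ and $L$ are nef, and that $bL-H$ is effective.

**Step 5: the contradiction.**

Logarithmic differentiation of the series in (13) gives
$$(j+1)A_{j+1}=(3j+M-y)A_j-2(j+M-1)A_{j-1}.$$
For $1\le j\le f-1$ the left side is nonnegative. Since $y\ge1$, it follows that
$$A_{j-1}\le\left(1+\frac{j+1-M}{2(j+M-1)}\right)A_j.$$
The factor is at most 1 when $j<M$. There are at most $k$ other values of $j$, and for them it is at most $1+k/(3M)<2^{1/3}$. By (11), $2^k\le b^3$. Step 4 now gives
$$A_{15}\le2^{k/3}A_{f-1}\le2b^7.\tag{14}$$

On the other hand, writing $1-2t=(1-t)-t$ in (13) gives
$$A_{15}=\sum_{i=0}^y(-1)^i\binom yi\binom{M+14}{15-i}.$$
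In absolute value, each term is at most $60/M<3/4$ times the preceding one. Therefore
$$A_{15}\ge\frac14\binom{M+14}{15}\ge\frac{(4b/5)^{15}}{4\cdot15!}>6\cdot10^{-15}\,b^{15}>60\,b^7,$$
because $b>100$. This contradicts (14). Hence $r\le99$, and the Theorem is proved. ∎
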